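# Global admissible weak solutions of the compressible Euler equations for all finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $d\ge2$, on the torus and on $\mathbb R^d$, we prove that every datum with finite mass, finite energy and entropy bounded below has a global weak solution of the compressible Euler equations that satisfies the entropy inequality and whose energy never exceeds its initial value. Vacuum is allowed. The result covers the full system for all $\gamma>1$, the isentropic system for $1<\gamma\le1+2/d$, and pressureless gases with measure data. For gases with pressure there is a critical time $T_*\in[0,\infty]$: admissible solutions are unique before it and non-unique immediately after it. On the torus our solutions conserve the total energy and satisfy the local energy equation for $t>T_*$. An example shows that the local energy equation cannot be required before $T_*$.

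## 1. Introduction

Let $d\ge2$, and let $\Omega$ be $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ or $\mathbb R^d$. Fix $\kappa>0$ and $\gamma>1$, and put $c=1/(\gamma-1)$. The Euler equations for density $\rho$, velocity $v$ and specific entropy $s$ are

$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p=0,\qquad p=\kappa\rho^\gamma\exp s,\tag{1.1}$$

$$\partial_t(\rho s)+\operatorname{div}(\rho s v)\ge0,\tag{1.2}$$

$$\partial_te+\operatorname{div}((e+p)v)=0,\qquad e=\tfrac12\rho|v|^2+cp.\tag{1.3}$$

This is the *full* system. In the *isentropic* system $s\equiv0$, all entropy variables are omitted, and (1.3) is usually relaxed to an inequality.

Write $U=(\rho,m,S)=(\rho,\rho v,\rho s)$. For $\rho>0$ and $S\ge0$ let
$$P(\rho,S)=\kappa\rho^\gamma\exp(S/\rho),\qquad \eta(U)=\frac{|m|^2}{2\rho}+cP(\rho,S).$$
Put $\eta(0)=0$, and $\eta=\infty$ in all other cases. Then $\eta$ is lower semicontinuous, convex, and strictly convex on its domain. The total energy is $E(U)=\int_\Omega\eta(U)\,dx$.

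A **datum** is a measurable $U_0$ with $0<\mu:=\int\rho_0<\infty$ and $E_0:=E(U_0)<\infty$, and with $S_0\not\equiv0$ in the full case. Any initial entropy that is bounded below can be normalised in this way by adding a constant to $s$ and changing $\kappa$.

An **admissible weak solution** is a triple $(\rho,v,s)$ with $\rho,s\ge0$ and $\rho\in L^\infty_tL^1_x$ that satisfies (1.1) and (1.2) in distributions on $[0,\infty)\times\Omega$ with datum $U_0$, and such that $E(U(t))\le E_0$ for a.e. $t$.

### Previous results

For arbitrary data, only measure-valued solutions were known to satisfy the energy inequality; see Cavalletti, Sedjro and Westdickenberg [CSW] and Breit, Feireisl and Hofmanová [BFH]. The authors of [CSW] point out that the convex integration method of De Lellis and Székelyhidi [DS] seemed to need an initial increase of energy. They ask whether it can promote measure-valued solutions to weak ones.

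Admissible weak solutions were known for *dense sets* of data.

- For the isentropic system this is due to Chen, Vasseur and Yu [CVY].
- Boutros and Markfelder [BM] obtained the local energy inequality as well, for $d=2,3$ and $1<\gamma\le1+2/d$. This is the range of exponents given by kinetic theory.
- For the full system on $\mathbb T^2$, locally in time, it is due to Chiodaroli and Feireisl [CF].

Existence of a solution of (1.1)–(1.3) for every finite-energy datum is Open Problem I in Feireisl's survey [F].

Multidimensional pressureless gases need not have sticky particle solutions [BN], although weakly generic data do [BD]. See [CSW, §1.1] for earlier work.

For the *incompressible* equations, Demmel and Wiedemann [DW] very recently constructed admissible weak solutions for every $L^2$ datum. They obtain energy equality for almost every time, remark that non-uniqueness is equivalent to the existence of a subsolution with an energy deficit, and leave local admissibility open.

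### Results

**Theorem 1.** *Let $\gamma>1$ for the full system, and $1<\gamma\le1+2/d$ for the isentropic system. For every datum $U_0$ there is $T_*\in[0,\infty]$ such that the following hold.*

*(a) There is a global admissible weak solution. It is weakly continuous in time, satisfies $E(U(t))\le E_0$ for every $t$, and satisfies (1.2) with equality.*

*(b) All admissible weak solutions coincide on $(0,T_*)$ and have energy $E_0$ there. For each $T>T_*$, infinitely many solutions as in (a) are pairwise distinct on $(0,T)$.*

*(c) If $\Omega=\mathbb T^d$, these solutions can be chosen so that $E(U(t))=E_0$ for every $t\ne T_*$. Moreover, on $(T_*,\infty)\times\mathbb T^d$ the functions $\rho,1/\rho,v,s$ are locally bounded and the local energy equation (1.3) holds.*

*(d) For every measure-valued solution in the class $\mathcal S$ of Section 2, there are solutions as in (a) and (c), with the same datum, whose variables $U$ converge to it weakly, locally uniformly in time.*

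By (a) and (b), $T_*$ is no later than the first time at which some admissible solution dissipates energy or produces entropy, for example in a shock.

**Theorem 2.** *Let $\rho_0$ be a finite nonnegative measure on $\Omega$ and let $v_0\in L^2(\rho_0)$. The pressureless system, that is (1.1) with $p=0$, has a global distributional solution with this datum. The measures $(\rho,\rho v)$ are weakly\* continuous in time, and $\int|v|^2d\rho\le\int|v_0|^2d\rho_0$ for every $t$, with equality for a.e. $t$.*

**Theorem 3.** *For every $\gamma>1$, and for both the full and the isentropic system, there is a datum on $\mathbb T^d$ with the following property. On no interval $[0,T)$ is there a solution with integrable fluxes that satisfies (1.1), (1.2) and (1.3) in distributions with this datum, even if "$=$" is relaxed to "$\le$" in (1.3).*

The finite-energy question in [F] therefore has a negative answer as literally posed. The answer is positive, for entropy bounded below, if the energy balance is imposed in integrated form up to $T_*$ and in local form afterwards.

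We do not treat isentropic gases with $\gamma>1+2/d$ or domains with boundary. For bounded data we do not decide whether (1.3) can be made to hold up to and across $T_*$. The solutions of Theorem 2 are in general not sticky.

### Method and credit

We restart measure-valued solutions to discard their energy defect, as in [BFH]. We then take convex combinations to create an energy gap, and spend the gap on regularisation. This is also the strategy of [DW]. Two further ideas are needed for gases.

1. We regularise by averaging over exact symmetries: random Galilean boosts and random changes of time. This produces no error terms, so it works with vacuum and on $\mathbb R^d$, where no constant stress is available to absorb errors.
2. Any two states with equal pressure are joined by a contact discontinuity. For the full system we show that such states already generate the whole interior of the relaxed state space (Lemma 5). This realises the entropy flux and removes the restriction on $\gamma$.

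Treating the energy flux as an unknown follows [GK, M, BM]. Density oscillations of contact type appear in [GKS]. The conversion of isentropic pressure defect into kinetic stress follows [CVY, BM]. The proofs below use none of these results as black boxes.

## 2. Subsolutions

Consider vectors $w=(\rho,m,S,J,K,p)$, with $J\in\mathbb R^d$ and $K$ a symmetric matrix, and the linear system
$$\partial_t\rho+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}K+\nabla p=0,\qquad\partial_tS+\operatorname{div}J=0.\tag{2.1}$$
Put $e(w)=\frac12\operatorname{tr}K+cp$. Let $\mathcal K$ be the set of all
$$w[\rho,v,s]=(\rho,\ \rho v,\ \rho s,\ \rho sv,\ \rho v\otimes v,\ \kappa\rho^\gamma\exp s),\qquad\rho,s\ge0,\ v\in\mathbb R^d.$$
Let $\mathcal C$ be its closed convex hull, and let $\mathcal L$ be the set of affine functions that are nonnegative on $\mathcal K$. Then $w\in\mathcal C$ if and only if $L(w)\ge0$ for all $L\in\mathcal L$. Also $w\in\operatorname{int}\mathcal C$ if and only if $L(w)>0$ for all $L\in\mathcal L\setminus\{0\}$.

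Fix $r$ with $1<r<\min\{\frac{2\gamma}{\gamma+1},\frac d{d-1}\}$.

**Lemma 1.** *Let $w\in\mathcal C$.*

*(i) We have $\rho,S,p\ge0$, $K\ge0$ and $|U|^r+|J|^r\le C(\rho+e(w))$.*

*(ii) We have $\eta(U)\le e(w)$, with equality only if $w\in\mathcal K$. If $\rho>0$, then $K\ge m\otimes m/\rho$ and $p\ge P(\rho,S)$.*

*(iii) Increasing $p$, or adding a positive multiple of $\mathrm{Id}$ to $K$, preserves both $\mathcal C$ and $\operatorname{int}\mathcal C$.*

*Proof.* A closed convex condition that holds on $\mathcal K$ holds on $\mathcal C$.

For $1<q\le\gamma$ and $\theta=(q-1)/(\gamma-1)$, we have on $\mathcal K$
$$(\rho(1+s)^2)^q\le C\rho^{1-\theta}(\rho^\gamma\exp s)^\theta\le C(\rho+p).$$
Young's inequality gives $(\rho(1+s)|v|)^r\le\rho|v|^2+(\rho(1+s)^2)^{r/(2-r)}$. Taking $q=r$ and $q=r/(2-r)$ proves (i).

The inequalities in (ii) follow from convexity. For $u\in\mathbb R^d$ put $K_u=K-m\otimes u-u\otimes m+\rho u\otimes u$. On $\mathcal K$ we have $K_u\ge0$ and, since $\rho s^2\le Cp^{1/\gamma}$,
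$$|J-Su|\le Cp^{1/(2\gamma)}(\operatorname{tr}K_u)^{1/2}.$$
The right side is concave in $w$, so this holds on $\mathcal C$. Suppose $\eta(U)=e(w)$. If $\rho>0$, take $u=m/\rho$. Then $K_u=0$, $p=P(\rho,S)$ and $J=Su$, so $w\in\mathcal K$. If $\rho=0$, then $U=0$, so $e(w)=0$ and $w=0\in\mathcal K$.

For (iii), let $L\in\mathcal L$. Letting $\rho\to\infty$ shows that its coefficient of $p$ is nonnegative. Letting $|v|\to\infty$ shows that its coefficient of $K$ is positive semidefinite. ∎

Call a vector measure $w$ *$\mathcal C$-valued* if $L(w)$ is a nonnegative measure for every $L\in\mathcal L$, the constant term of $L$ multiplying Lebesgue measure.

A **subsolution** on a closed time interval is a distributional solution $w$ of (2.1) such that:

- $U$ is bounded and weakly continuous with values in $L^r(\Omega)$, and $J\in L^\infty_tL^r_x$;
- $K$ and $p$ are bounded, weakly\* measurable families of finite measures;
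- $w(t)$ is $\mathcal C$-valued for a.e. $t$.

Its energy is $\mathcal E_w(t)=\int_\Omega e(w(t))$. Let $\mathcal S$ be the set of subsolutions on $[0,\infty)$ with $U(0)=U_0$ and $\mathcal E_w\le E_0$ a.e. These are measure-valued solutions described through their moments. As in [CSW], they conserve entropy.

Since $r'>d$, testing (2.1) with cutoffs $\varphi(x/R)$ shows that $\int\rho$ and $\int S\in[0,\infty]$ are constant in time. By Lemma 1(i), $\mathcal S$ is bounded in the norms above. It is therefore closed under countable convex combinations. Subsolutions can be concatenated at any time at which their values of $U$ agree.

The absolutely continuous part of $w(t)$ takes values in $\mathcal C$, and the singular parts of $K$ and $p$ are nonnegative. Hence, for a.e. $t$,
$$E(U(t))\le\mathcal E_w(t),\quad\text{with equality only if $w(t)$ is a $\mathcal K$-valued function.}\tag{2.2}$$
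As $E$ is weakly lower semicontinuous, every $w\in\mathcal S$ satisfies $E(U(t))\le E_0$ for *every* $t$.

**Lemma 2.** *For every datum $U_0$ there is a subsolution on $\mathbb R$ with $U(0)=U_0$ and $\mathcal E_w\le E(U_0)$.*

*Proof.* Choose $v_{0,n}\in C_c^\infty$ converging to $v_0$ in $L^2(\rho_0\,dx)$, and $\varepsilon_n\downarrow0$ with $\varepsilon_n\|v_{0,n}\|_2^2\to0$. Let $V_n\ni v_{0,n}$ be increasing finite-dimensional subspaces of $C_c^\infty(\Omega;\mathbb R^d)$ whose union is dense in the $C^1$ norm.

We look for $v(t)\in V_n$ with $v(0)=v_{0,n}$ and flow $X$. We set $\rho=X_\#\rho_0$ and $s\circ X=s_0$, and require
$$\frac d{dt}\int(\rho+\varepsilon_n)v\cdot\varphi=\int(\rho v\otimes v+p\,\mathrm{Id}):\nabla\varphi\qquad(\varphi\in V_n).$$
In Lagrangian variables this reads $\partial_tX=v\circ X$ and
$$\int\rho_0\,[(\partial_tv+v\cdot\nabla v)\cdot\varphi]\circ X+\varepsilon_n\int\partial_tv\cdot\varphi=\int p_0(\det\nabla X)^{1-\gamma}(\operatorname{div}\varphi)\circ X .$$
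This is a locally Lipschitz ODE for $(X-\mathrm{id},v)\in C_b^1\times V_n$ on the open set $\inf\det\nabla X>0$. Taking $\varphi=v(t)$ shows that $E(U(t))+\frac12\varepsilon_n\|v(t)\|_2^2$ is constant. So $v$ stays bounded in $V_n$, and the solution exists for all $t\in\mathbb R$.

The functions $w_n=w[\rho,v,s]$ satisfy the first and third equations of (2.1) exactly. They are bounded by Lemma 1(i), and $\varepsilon_nv\to0$ in $L^\infty_tL^2_x$. Pass to a weak\* limit, using Arzelà–Ascoli for $U_n$. The equations, the datum, the inequalities $L(w_n)\ge0$ and the energy bound all pass to the limit. ∎

## 3. The critical time

Define
$$T_*=\inf\{t\ge0:\ E(U(t))<E_0\text{ for some }w\in\mathcal S\}\in[0,\infty].$$

**Lemma 3.** *(i) All $w\in\mathcal S$ have the same $U(t)$ for finite $t\le T_*$, and are $\mathcal K$-valued for a.e. $t<T_*$. Every admissible weak solution agrees with them a.e. on $(0,T_*)\times\Omega$.*

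*(ii) If $T_*<\infty$, there are $w\in\mathcal S$ and a nondecreasing $G:(T_*,\infty)\to(0,E_0]$ with $\mathcal E_w\le E_0-G$ a.e. on $(T_*,\infty)$.*

*Proof.* (i) For $t<T_*$, any two elements of $\mathcal S$ and their midpoint all satisfy $E(U(t))=E_0$. By strict convexity they have the same $U(t)$. Weak continuity extends this to $t=T_*$. They are $\mathcal K$-valued by (2.2).

Now let $(\rho,v,s)$ be an admissible weak solution, with $S=\rho s$ and $J=\rho sv$. Mollify in space and put
$$S_\varepsilon=S*\phi_\varepsilon+\varepsilon,\qquad b_\varepsilon=(J*\phi_\varepsilon)/S_\varepsilon.$$
The field $b_\varepsilon$ is bounded and Lipschitz in $x$, and $S_\varepsilon$ is a supersolution of $\partial_t\sigma+\operatorname{div}(\sigma b_\varepsilon)=0$. By comparison, the solution with datum $S_0*\phi_\varepsilon+\varepsilon$ equals $\theta_\varepsilon S_\varepsilon$ with $0\le\theta_\varepsilon\le1$.

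Let $\theta$ be a weak\* limit of $\theta_\varepsilon$. Then $\partial_t(\theta S)+\operatorname{div}(\theta J)=0$ with datum $S_0$. The vector $(\rho,m,\theta S,\theta J,\rho v\otimes v,p)$ is $w[\rho,v,\theta s]$ with increased pressure. It therefore belongs to $\mathcal S$, after modification on a null set of times. For a.e. $t<T_*$ it is $\mathcal K$-valued, which forces $\theta S=S$.

(ii) Choose $w_k\in\mathcal S$ and $t_k\ge T_*$ with $t_k\to T_*$ and $E(U_k(t_k))=E_0-\delta_k<E_0$. On $[t_k,\infty)$, replace $w_k$ by the subsolution of Lemma 2 starting from $U_k(t_k)$. Then take
$$w=\sum_{k\ge1}2^{-k}w_k,\qquad G(t)=\sum_{t_k<t}2^{-k}\delta_k.\qquad∎$$

## 4. Regularisation by symmetries

Let $\mathcal I=(0,\infty)$ if $\Omega=\mathbb T^d$, and $\mathcal I=(0,\infty)\setminus\{2^{-j}:j\ge1\}$ if $\Omega=\mathbb R^d$.

**Proposition 4.** *Let $w$ be a subsolution on $[0,\infty)$ such that $U(0)$ is a datum of mass $\mu$. Suppose $\mathcal E_w\le\bar E-G$ a.e., where $G:(0,\infty)\to(0,\bar E]$ is nondecreasing. For small $\varepsilon>0$ there is a subsolution $w^\varepsilon$ with $U^\varepsilon(0)=U(0)$ such that:*

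- *$w^\varepsilon$ is continuous on $\mathcal I\times\Omega$, and smooth there if $\Omega=\mathbb T^d$;*
- *$w^\varepsilon\in\operatorname{int}\mathcal C$ on $\mathcal I\times\Omega$, and $\mathcal E_{w^\varepsilon}<\bar E$ on $\mathcal I$;*
- *$U^\varepsilon(t)\rightharpoonup U(t)$ for every $t$ as $\varepsilon\to0$.*

*Proof.* **Step 1: a random change of time (only for $\mathbb R^d$).** Extend $w$ to $t<0$ by Lemma 2, with energy at most $\bar E$. Let
$$D_\lambda w=(\rho,\lambda m,S,\lambda J,\lambda^2K,\lambda^2p).$$
For $|\lambda|\ge1$, Lemma 1(iii) gives $D_\lambda\mathcal C\subset\mathcal C$. Moreover $D_\lambda w(\tau_0+\lambda t)$ solves (2.1).

Put $t_0=\infty$, and for $j\ge1$ put $t_j=2^{-j}$ and $\varepsilon_j=\varepsilon2^{-j}G(t_j)/\bar E$. Then
$$a(t):=\sum_{t_j<t}\varepsilon_j\le\varepsilon G(t)/\bar E.$$
Take independent random variables $\Lambda_j$ with continuous densities such that
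$$\mathbb E\Lambda_j=1,\qquad1\le|\Lambda_j|\le1+\varepsilon_j.$$
They are obtained by mixing a density on $[1,1+\varepsilon_j]$ with its mirror image. Necessarily $\mathbb P(\Lambda_j<0)\le\varepsilon_j$, so almost surely only finitely many $\Lambda_j$ are negative. Define
$$\lambda(t)=\prod_{t_j<t}\Lambda_j,\qquad\tau(t)=\int_0^t\lambda,\qquad\bar w(t)=\mathbb E\big[D_{\lambda(t)}w(\tau(t))\big].$$
Note that $1\le|\lambda(t)|\le\exp a(t)$.

For $t\in(t_j,t_{j-1})$ we have $\lambda(t)=\lambda(t_j)\Lambda_j$ and $\tau(t)=\tau(t_j)+\lambda(t_j)\Lambda_j(t-t_j)$. Here $\Lambda_j$ is independent of $(\lambda(t_j),\tau(t_j))$. Integrating first in $\Lambda_j$ writes $\bar w(t)$ as an integral of $w(t')$ against kernels that depend continuously on $t$ in $L^1(dt')$. So on this interval $\bar w$ is well defined, norm-continuous and $\mathcal C$-valued, and it solves (2.1).

At $t_j$ the functions $\bar\rho$ and $\bar S$ are weakly continuous. So is $\bar m$, because
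$$\mathbb E[\Lambda_j\lambda(t_j)m(\tau(t_j))]=\mathbb E[\lambda(t_j)m(\tau(t_j))].$$
Also $\bar U(t)\rightharpoonup U(0)$ as $t\to0$. Thus $\bar w$ is a subsolution with the same initial value.

With probability at least $1-a(t)$, no factor of $\lambda(t)$ is negative, and then $\tau(t)\ge t$. Hence, for $\varepsilon\le1/8$,
$$\mathcal E_{\bar w}(t)\le\exp(2a(t))\big(\bar E-(1-a(t))G(t)\big)\le\bar E-\tfrac12G(t).$$
As $\varepsilon\to0$, $(\lambda(t),\tau(t))\to(1,t)$ in probability, so $\bar U(t)\rightharpoonup U(t)$. Rename $\bar w$ as $w$.

**Step 2: a Galilean average.** The boost
$$B_\xi w=(\rho,\ m+\rho\xi,\ S,\ J+S\xi,\ K+m\otimes\xi+\xi\otimes m+\rho\,\xi\otimes\xi,\ p)$$
is linear and preserves $\mathcal K$, hence $\mathcal C$. Choose $\ell$, smooth on $(0,\infty)$, with
$$\ell(0)=\ell'(0)=0,\qquad0<\ell''(t)\le\varepsilon G(t)\exp(-t).$$
Then $\ell'^2+\ell\ell''\le2\varepsilon^2G^2$. With $\zeta_1,\zeta_2$ independent standard Gaussian vectors in $\mathbb R^d$, put
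$$\tilde w(t,x)=\mathbb E\Big[B_{\ell'\zeta_1+\sqrt{\ell\ell''}\,\zeta_2}\;w(t,x-\ell\zeta_1)\Big].\tag{4.1}$$

To write this out, let $g(t,y)$ be the density of $\ell(t)\zeta_1$, let $b=\ell\ell'$, and set
$$g_1=\frac{\ell'}\ell\,yg=-b\nabla g,\qquad g_2=\Big(\frac{\ell'^2}{\ell^2}\,y\otimes y+\ell\ell''\,\mathrm{Id}\Big)g=b^2\nabla^2g+b'g\,\mathrm{Id}.$$
Then (4.1) means
$$\tilde\rho=\rho*g,\quad\tilde m=m*g+\rho*g_1,\quad\tilde S=S*g,\quad\tilde J=J*g+S*g_1,\quad\tilde p=p*g,$$
$$\tilde K_{ik}=K_{ik}*g+m_i*g_{1,k}+m_k*g_{1,i}+\rho*g_{2,ik}.$$
Since $\partial_tg=b\Delta g$, we have $\partial_tg+\operatorname{div}g_1=0$ and $\partial_tg_1+\operatorname{div}g_2=0$. The product rule now shows that $\tilde w$ solves (2.1). Because $\int g_1=0$,
$$\mathcal E_{\tilde w}=\mathcal E_w+\frac{d\mu}2(\ell'^2+\ell\ell'')=\mathcal E_w+\frac{d\mu}4(\ell^2)''.\tag{4.2}$$

If $\Omega=\mathbb T^d$, we also add $\ell''(t)$ to $\tilde p$, which does not affect (2.1). In both cases $\mathcal E_{\tilde w}\le\bar E-G/4$ for small $\varepsilon$. Since $\ell,\ell'\to0$ as $t\to0$ or $\varepsilon\to0$, the initial value and the convergence to $U$ are retained. On $\mathbb R^d$, Step 1 makes $\tilde w$ continuous on $\mathcal I\times\mathbb R^d$.

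**Step 3: $\tilde w$ takes values in $\operatorname{int}\mathcal C$.** Fix $t>0$ such that $w(t)$ is $\mathcal C$-valued. Let $L\in\mathcal L$ and suppose $L(\tilde w(t,x))=0$. Write $A$ for the coefficient of $K$ in $L$, and $\beta\ge0$ for the coefficient of $p$.

Each $L(B_\xi w(t))$ is a nonnegative measure, and the shift and the boost in (4.1) have an everywhere positive joint density. Hence
$$L(B_\xi w(t))=0\quad\text{for all }\xi.$$
On the torus we also get $\beta=0$, from the added pressure.

The part quadratic in $\xi$ is $(A:\xi\otimes\xi)\rho$, so $A=0$. Then $L(w[\rho,v,s])$ is affine in $v$ and nonnegative, hence independent of $v$. So
$$L=\alpha+a_1\rho+a_2S+\beta p,\qquad\alpha=L(0)\ge0.$$
On the torus $\beta=0$, and letting $\rho\to\infty$ in $L(w[\rho,0,s])\ge0$ gives $a_1,a_2\ge0$. On $\mathbb R^d$, the identity $L(w(t))=0$ forces $\alpha=0$, since $\rho,S\in L^r$ and $p$ is finite. Dividing by $\rho$ and letting $\rho\to0$ then gives $a_1,a_2\ge0$.

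Thus all coefficients are nonnegative. Since $\rho(t)$, $S(t)$ and $p(t)$ are nonzero nonnegative measures, $L(w(t))=0$ gives $L=0$. This completes the proof for $\mathbb R^d$.

On the torus, the same argument applies to every $\mathcal C$-valued measure with the given total mass and total entropy and with energy at most $\bar E$. These measures form a weak\* compact set. So, for a.e. $t$ in a compact subset of $(0,\infty)$ and all $x$, the values $\tilde w(t,x)$ lie in one compact convex subset of $\operatorname{int}\mathcal C$.

**Step 4: smoothing in time (only for $\mathbb T^d$).** Rename $\tilde w$ as $w$ and put $M=K+p\,\mathrm{Id}$. All spatial derivatives of $w$ are locally bounded. In this step, convolutions are in time.

Let $\phi_h$ be an even mollifier, and let $\psi_h$ be the compactly supported solution of $\psi_h''=\phi_h-\delta_0$. Then $\|\psi_h\|_1+\|\psi_h'\|_1\le Ch$ for $h\le1$. Let $(\chi_j)$ be a smooth, locally finite partition of unity on $(0,\infty)$ with compact supports. For small $h_j$ put
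$$\Psi=\sum_j\chi_j\,(M*\psi_{h_j}),\qquad\Phi=\sum_j\chi_j\,(J*\psi_{h_j}').$$
Define $\hat w$ by
$$\hat\rho=\rho+\operatorname{div}\operatorname{div}\Psi,\quad\hat m=m-\partial_t\operatorname{div}\Psi,\quad\hat S=S-\operatorname{div}\Phi,\quad\hat J=J+\partial_t\Phi,$$
$$\hat p=\sum_j\chi_j\,(p*\phi_{h_j}),\qquad\hat K=M+\partial_t^2\Psi-\hat p\,\mathrm{Id}.$$
Then $\hat w$ solves (2.1). Using (2.1) for $w$, we find
$$\hat w=\sum_j\chi_j\,(w*\phi_{h_j})+\sum_jR_j.$$
Only the $m$, $J$ and $K$ components of $R_j$ are nonzero. They equal, respectively,
$$-\chi_j'\operatorname{div}M*\psi_{h_j},\qquad\chi_j'\,J*\psi_{h_j}',\qquad2\chi_j'\,M*\psi_{h_j}'+\chi_j''\,M*\psi_{h_j}.$$
So $\|R_j\|_\infty\le C_jh_j$. The sum $\sum R_j$ is smooth, because $\sum\chi_j'=\sum\chi_j''=0$ and each difference $\psi_h-\psi_{h'}$ is smooth.

By the last paragraph of Step 3, we may choose the $h_j$ so small that $\hat w\in\operatorname{int}\mathcal C$, $\mathcal E_{\hat w}<\bar E$ and $|\hat U-U|\le\varepsilon\min(t,1)$. Take $w^\varepsilon=\hat w$. ∎

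## 5. Convex integration with contact discontinuities

We append an energy flux $Q\in\mathbb R^d$. Write $W=(w,Q)$ and $W[\rho,v,s]=(w[\rho,v,s],(e+p)v)$, and consider the linear system
$$(2.1)\quad\text{and}\quad\partial_te(w)+\operatorname{div}Q=0.\tag{5.1}$$
One parameter $\pi=\pi(w)>0$ will be frozen.

- **Full case.** Here $\pi=p$ and $\mathbb V=\{W:p=0\}$. We call $w$ *strict* if $w\in\operatorname{int}\mathcal C$.
- **Isentropic case**, where we now also allow $\kappa=0$. Here $\pi=\rho$ and $\mathbb V=\{W:\rho=p=0\}$. We call $w$ *strict* if $\rho>0$, $p=\kappa\rho^\gamma$ and $K>m\otimes m/\rho$.

Let $\mathcal K_\pi$ be the set of all $W[\rho,v,s]$ with the given value of $\pi$. It lies in a translate of $\mathbb V$. Interiors of its convex hull and of polytopes are taken in that translate.

**Lemma 5.** *If $\bar w$ is strict and $\bar Q\in\mathbb R^d$ is arbitrary, then $(\bar w,\bar Q)\in\operatorname{int}\operatorname{conv}\mathcal K_{\pi(\bar w)}$.*

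*Proof.* Let $L$ be a nonconstant affine function of the non-frozen variables with $L\ge0$ on $\mathcal K_{\pi(\bar w)}$. We must show $L(\bar w,\bar Q)>0$. Since $Q$ is the only component that is cubic in $v$, the function $L$ does not depend on $Q$.

In the isentropic case, $L=\alpha+a\cdot m+A:K$ with $A\ge0$. If $A=0$ then $a=0$ too, so $A\ne0$. Comparing with the state of velocity $\bar m/\bar\rho$ gives $L(\bar w)\ge A:(\bar K-\bar m\otimes\bar m/\bar\rho)>0$.

In the full case, $L(w[\rho,v,s])=\alpha+\rho\,q(v,s)$ for a polynomial $q$. At pressure $\bar p$ the density is $\rho_s=(\bar p/\kappa)^{1/\gamma}\exp(-s/\gamma)$. So $\alpha+\rho_sq(v,s)\ge0$, and $s\to\infty$ gives $\alpha\ge0$. A state with arbitrary pressure $p$ has $\rho=(p/\bar p)^{1/\gamma}\rho_s$. By concavity,
$$\rho\,q(v,s)\ge-\alpha(p/\bar p)^{1/\gamma}\ge-\alpha-\frac{\alpha(p-\bar p)}{\gamma\bar p}.$$
Thus $L+\alpha(p-\bar p)/(\gamma\bar p)$ belongs to $\mathcal L\setminus\{0\}$. It is positive at $\bar w\in\operatorname{int}\mathcal C$, where it equals $L(\bar w)$. ∎

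**Lemma 6.** *Let $H$ be a multiple of $W_1-W_2$, where $W_1,W_2\in\mathcal K_\pi$. There is a phase $\vartheta=n\cdot x-\sigma t$ with $|n|=1$ and the following property. For each $\chi\in C_c^\infty(\mathbb R^{1+d})$ there are smooth $\mathbb V$-valued solutions $Y_N$ of (5.1), supported in $\operatorname{supp}\chi$, such that $Y_N=H\chi\cos(N\vartheta)+O(1/N)$ uniformly.*

*Proof.* Since $d\ge2$, we can choose $n\perp v_1-v_2$. Put $\sigma=n\cdot v_1=n\cdot v_2$ and write $H=(\rho,m,S,J,K,0,Q)$. The two pressures agree, so the operators
$$\mathcal A_0=\rho\,\partial_t+m\cdot\nabla,\quad\mathcal A_1=m\,\partial_t+K\nabla,\quad\mathcal A_2=\tfrac12(\operatorname{tr}K)\partial_t+Q\cdot\nabla,\quad\mathcal A_3=S\,\partial_t+J\cdot\nabla$$
all annihilate $\vartheta$.

For a vector field $h$ let $\mathcal Rh=\nabla h+\nabla h^T-(\operatorname{div}h)\mathrm{Id}$, so that $\operatorname{div}\mathcal Rh=\Delta h$. Put
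$$u=-N^{-6}\chi\cos(N\vartheta),\qquad h=\mathcal A_1\Delta u-\partial_t\nabla\mathcal A_0u.$$
Define $Y_N=H\Delta^3u-(0,m',0,J',K',0,Q')$, where
$$m'=\nabla\Delta^2\mathcal A_0u,\quad J'=\nabla\Delta^2\mathcal A_3u,\quad K'=\mathcal R\Delta h,\quad Q'=\nabla\big(\Delta^2\mathcal A_2u-\tfrac12\partial_t\operatorname{tr}\mathcal Rh\big).$$
Substitution gives (5.1). Each primed term is a sum of sixth-order operators applied to $u$, each containing a factor $\mathcal A_i$. These terms are therefore $O(1/N)$. Finally, $\Delta^3u=\chi\cos(N\vartheta)+O(1/N)$. ∎

A *cell* is an open dyadic cube of side at most $1/4$ in the coordinates $(x_1+t,\,x_1-t,\,x_2,\dots,x_d)$. No face of a cell lies in a hyperplane $t=\text{const}$. This is what gives conclusions at every time.

**Proposition 7.** *Let $O=\mathcal I\times\Omega$ with $\mathcal I\subset\mathbb R$ open. Let $W=(w,Q)$ be continuous on $O$, with $w$ strict. Then there are a locally finite tiling of $O$ by cells $\Gamma\Subset O$ and functions $Z_\Gamma$ such that:*

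*(i) $Z_\Gamma$ is bounded, vanishes outside $\Gamma$, is weakly continuous in time, and solves (5.1) on $\mathbb R\times\Omega$.*

*(ii) For every $t\in\mathcal I$ and a.e. $x$ we have $W+\sum_\Gamma Z_\Gamma=W[\rho,v,s]$, where $s\ge0$ and $\rho,1/\rho,v,s$ are locally bounded in $O$.*

*(iii) Each $Z_\Gamma$ can be chosen in infinitely many ways, and with $\sup_t\|Z_\Gamma(t)\|_{H^{-1}}$ arbitrarily small.*

*Proof.* Let $y_0\in O$. For a pair $(v_i,s_i)$, let $W_i(y)\in\mathcal K_{\pi(w(y))}$ be the state with this velocity and entropy. By Lemma 5 there are finitely many distinct pairs such that
$$W(y)\in\operatorname{int}\Pi(y),\qquad\Pi(y):=\operatorname{conv}\{W_i(y)\},$$
at $y=y_0$. By continuity this persists in an open neighbourhood of $y_0$ in $O$. Among the cells whose closure lies in one of these neighbourhoods, the maximal ones form a locally finite tiling.

Fix one such cell $\Gamma$, with its functions $W_i$ and its time slices $\Gamma_t$. Let $\mathcal X$ be the set of solutions $Z\in C_c^\infty(\Gamma;\mathbb V)$ of (5.1) with $W+Z\in\operatorname{int}\Pi$ on $\bar\Gamma$. It is convex, is bounded in $L^\infty$, and contains $0$. Put $\delta_Z=\min_i|W+Z-W_i|$.

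*Claim.* There is $c_0>0$ with the following property. For all $Z\in\mathcal X$ and $\varepsilon>0$ there is a sequence $Y_N$ such that $Z+Y_N\in\mathcal X$, $\sup_t\|Y_N(t)\|_{H^{-1}}\to0$, and
$$\int|Y_N(t)|^2dx\ge c_0\int_{\Gamma_t}\delta_Z^2\,dx-\varepsilon\qquad\text{for all }t.\tag{5.2}$$

To prove this, write $W+Z=\sum\omega_iW_i$ as a convex combination at $y\in\bar\Gamma$. Let $\omega_i\ge\omega_k$ be the two largest weights, and put $H_y=\frac12\omega_k(W_i-W_k)$. Since $|W+Z-W_i|\le C\omega_k$ and the $W_i$ are uniformly separated, we have $|H_y|\ge c_1\delta_Z(y)$, with $c_1>0$ independent of $Z$ and $y$.

Both points $W+Z\pm2H_y$ lie in $\Pi(y)$. So the segment $W+Z+[-1,1]H_y$ has distance at least $\frac12\operatorname{dist}(W+Z,\partial\Pi)$ from $\partial\Pi(y)$. This quantity has a positive minimum on $\bar\Gamma$.

Subdivide $\Gamma$ into small cells. In each, apply Lemma 6 with $H_y$ taken at the centre and a cutoff $0\le\chi\le1$, and let $Y_N$ be the sum of these waves. By uniform continuity, $Z+Y_N\in\mathcal X$ if the subdivision is fine and $N$ is large. Because of the orientation of the faces, the cutoffs can be taken equal to $1$ outside a set whose time slices all have arbitrarily small measure. On time slices, $\cos(N\vartheta)\rightharpoonup0$ and $\cos^2(N\vartheta)\rightharpoonup\frac12$, uniformly in $t$. This proves the claim.

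Now take $Z_0\in\mathcal X$ and $\varepsilon_0>0$. Use the claim to define $Z_k=Z_{k-1}+Y^k$ so that (5.2) holds with $Z=Z_{k-1}$ and $\varepsilon=2^{-k}$, and
$$\sup_t\|Y^k(t)\|_{H^{-1}}\le\varepsilon_02^{-k},\qquad\sup_t\Big|\int Y^k\cdot Y^i\,dx\Big|\le4^{-k}\quad(i<k).$$
Fix any $t$. The partial sums are bounded and the increments are almost orthogonal. Hence $\sum_k\|Y^k(t)\|_2^2<\infty$, and $Z_k(t)$ converges in $L^2$ to some $Z_\Gamma(t)$. By (5.2), $\delta_{Z_k}(t)\to0$ in $L^2(\Gamma_t)$. So $W+Z_\Gamma\in\{W_i\}$ a.e. in $\Gamma_t$, which gives (ii).

The convergence is uniform in time in $H^{-1}$, which gives (i). The limit lies within $\varepsilon_0$ of $Z_0$. Since $\mathcal X$ is convex and contains nonzero elements by Lemma 6, (iii) follows. ∎

## 6. Proof of Theorem 1

If $T_*=\infty$, Lemmas 2 and 3 prove everything. Suppose $T_*<\infty$.

Let $w^0\in\mathcal S$ be arbitrary, let $w^1$ be given by Lemma 3(ii), and let $0<\theta\le1$. The subsolution $(1-\theta)w^0+\theta w^1$ has energy at most $E_0-\theta G$ after $T_*$. Apply Proposition 4 to it with $\bar E=E_0$ and initial time $T_*$, shifting $\mathcal I$ accordingly. Call the result $w$.

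In the full case $w$ is strict. In the isentropic case, replace $(K,p)$ by
$$\big(K+(p-\kappa\rho^\gamma)\mathrm{Id},\ \kappa\rho^\gamma\big).$$
This preserves (2.1) and makes $w$ strict, by Lemma 1(ii). It changes $e(w)$ by $(\frac d2-c)(p-\kappa\rho^\gamma)\le0$. This is the only place where $\gamma\le1+2/d$ is used.

On $\mathbb R^d$, set $Q=0$. On $\mathbb T^d$, first add $\frac2d(E_0-\mathcal E_w(t))\mathrm{Id}$ to $K$. This preserves (2.1) and strictness, and makes $\mathcal E_w\equiv E_0$. Then set $Q=-\nabla\Delta^{-1}\partial_te(w)$, so that $W=(w,Q)$ is a smooth solution of (5.1) for $t>T_*$.

Proposition 7 gives $(\rho,v,s)$ on $\mathcal I\times\Omega$. By its part (i), the mass and the energy of each $Z_\Gamma(t)$ are constant in $t$, hence zero. Summing the nonnegative densities over the cells gives
$$\int\rho(t)\,dx=\mu,\qquad E(U(t))=\mathcal E_w(t)\le E_0\qquad\text{for every }t\in\mathcal I.\tag{6.1}$$
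By (6.1) and Lemma 1(i), all components of $Z=\sum Z_\Gamma$ other than $Q$ lie in $L^\infty_t(L^1+L^r)$. The cells are disjoint, so dominated convergence shows that $Z$ solves (2.1) on all of $\mathbb R\times\Omega$.

Continue $(\rho,v,s)$ to $t<T_*$ by the solution of Lemma 3(i). The result solves (1.1), and (1.2) with equality, with datum $U_0$. The equations give a weakly continuous representative. It agrees with the constructed one for all $t\in\mathcal I$, and it satisfies $E(U(t))\le E_0$ for all $t$. This proves (a).

The uniqueness in (b) is Lemma 3(i). For non-uniqueness, use Proposition 7(iii) in a cell contained in $(T_*,T)\times\Omega$; such a cell exists after subdividing the tiling. Different $Z_\Gamma$ give different $U$, because $U$ determines $W[\rho,v,s]$.

On the torus, both $W$ and the locally finite sum $Z$ solve (5.1) for $t>T_*$. This is (1.3). Together with (6.1) and $\mathcal E_w\equiv E_0$, it proves (c).

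For (d), let $\theta\to0$, and take $\varepsilon$ in Proposition 4 and the norms in Proposition 7(iii) sufficiently small. Then $U\to U^0$ in distributions. The $L^r$ bound and the equicontinuity given by (2.1) upgrade this to weak convergence in $L^r$, locally uniformly in time. ∎

## 7. Proof of Theorem 2

Let $\mu=\rho_0(\Omega)$, which we may assume positive, and let $E_0=\frac12\int|v_0|^2d\rho_0$. Consider free streaming,
$$(\rho,m,K)(t)=(x+tv_0(x))_\#\big[(1,v_0,v_0\otimes v_0)\rho_0\big].$$
It is narrowly continuous, solves (2.1) with $p=0$, and satisfies $\frac12\int\operatorname{tr}K=E_0$. By Jensen's inequality, $m=v\rho$ with $K\ge v\otimes v\,\rho$. Put $E(t)=\frac12\int|v|^2d\rho$ and
$$T=\sup\{t\ge0:\ E=E_0\text{ a.e. in }(0,t)\}.$$
For a.e. $t<T$ we have $K=v\otimes v\,\rho$, so free streaming is a solution up to time $T$. If $T=\infty$ we are done.

Otherwise shift time so that $T=0$. There are $t_k>0$ with $t_k\downarrow0$ and $E(t_k)=E_0-\delta_k<E_0$. Let $w_k$ follow the original free streaming until $t_k$, and then stream freely from $(\rho(t_k),v(t_k))$. The sum $w=\sum2^{-k}w_k$ solves (2.1) and is narrowly continuous on $\mathcal I=(0,\infty)\setminus\{t_k\}$. Its energy is exactly $E_0-G(t)$, where $G(t)=\sum_{t_k<t}2^{-k}\delta_k$.

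Define $\ell=\sqrt f$ by $\frac{d\mu}4f''=G$ and $f(0)=f'(0)=0$. On every interval $(0,t)$, the function $f''$ is positive, nondecreasing and nonconstant. Hence
$$f'^2=2\int_0^tf''f'<2f''f,\qquad\text{that is,}\qquad\ell\ell''=\frac{f''}2-\frac{f'^2}{4f}>0.$$
Also $\ell'^2\le f''/2\to0$ as $t\to0$.

Form the Galilean average (4.1). The kernels $g$ and $g_1$ are locally Lipschitz in time, so $\tilde w$ solves (2.1). It has the same initial density and momentum as $w$, and it is continuous on $\mathcal I\times\Omega$. By (4.2) its energy is exactly $E_0$. It is strict, because $\tilde\rho>0$ and Jensen's inequality gives
$$\tilde K-\tilde m\otimes\tilde m/\tilde\rho\ge\ell\ell''\tilde\rho\,\mathrm{Id}>0.$$

Apply Proposition 7 with $\kappa=0$ and $Q=0$. As in (6.1), the result has mass $\mu$ and energy $E_0$ for $t\in\mathcal I$. So the $m$ and $K$ components of $Z$ lie in $L^\infty_tL^1_x$, and $Z$ solves (2.1) on $\mathbb R\times\Omega$. We obtain a distributional solution. Lower semicontinuity of the kinetic energy gives the bound at every time for its weakly\* continuous representative. ∎

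## 8. Proof of Theorem 3

We use very fast approximation by smooth solutions. This is the mechanism behind generic uniqueness for the two-dimensional incompressible Euler equations; compare [G].

Choose smooth functions $b_k\ge0$ on $\mathbb T$ inductively, with $f_k=b_1+\dots+b_k$, such that
$$\|b_k\|_3\ge k,\qquad\|b_{k+1}\|_2\le2^{-k-1}\min_{i\le k}\exp(-i\|f_i'\|_\infty).$$
Then $f=\sum b_k$ lies in $L^2\setminus L^3$, and $\|f-f_k\|_2\le2^{-k}\exp(-k\|f_k'\|_\infty)$.

Take $\rho_0=1$ and $v_0=(f(x_2),0,\dots,0)$. Take $s_0=\bar s$, where $\bar s=1$ in the full case and $\bar s=0$ in the isentropic case. Put $\bar p=\kappa\exp\bar s$.

Suppose a solution of the kind described in the theorem exists on $[0,T)$. We do not assume $s\ge0$. Testing with functions of time alone gives, for a.e. $t$,
$$\int\rho=1,\qquad\int\rho s\ge\bar s,\qquad\int e\le E_0.$$
Two applications of Jensen's inequality give
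$$\int p\ge\kappa\Big(\int\rho\exp(s/\gamma)\Big)^\gamma\ge\bar p,$$
with equality throughout only if $\rho=1$ and $s=\bar s$.

Let $u_k=(f_k(x_2),0,\dots,0)$ and
$$R_k(t)=E_0-c\bar p-\int\rho v\cdot u_k+\tfrac12\int\rho|u_k|^2.$$
The energy bound gives
$$R_k(t)\ge\tfrac12\int\rho|v-u_k|^2+c\Big(\int p-\bar p\Big).$$
By (1.1), $R_k$ has an absolutely continuous representative with $R_k(0)=\frac12\|f-f_k\|_2^2$ and
$$R_k'=-\int\rho\,(v_1-f_k)\,v_2\,f_k'\le\|f_k'\|_\infty R_k.$$
Gronwall's inequality shows that $R_k(t)\to0$ for each $t$. Hence $\rho=1$, $s=\bar s$ and $v=v_0$ a.e. The energy flux then has modulus at least $\frac12f^3$, which is not integrable. This is a contradiction. ∎

The same argument shows that the stationary shear flow is the only admissible weak solution with this datum. In the setting of Theorem 1 this means $T_*=\infty$, so the restriction to $t>T_*$ in Theorem 1(c) cannot be removed.
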